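\documentclass[10pt]{article}
\usepackage{amssymb,amsfonts,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathcal A}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\di}{div}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\tr}{tr}

\title{Mean Curvature Flow in Riemannian three-manifolds\\ under uniform convergence of the metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let smooth metrics $g_i$ on a three-manifold converge to a smooth metric $g$ in the $C^0$ topology only. We prove that mean curvature flow passes to the limit if the scalar curvatures are uniformly bounded below, or merely if their negative parts are bounded in $L^{3/2}$. Every limit of weak set flows for $g_i$ is a weak set flow for $g$, and on closed manifolds the level set solutions converge uniformly, through all singularities. No bound is assumed on the Ricci curvature, on derivatives of the metrics, or on the area of the flows. The exponent $3/2$ is optimal.
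\end{abstract}

\section{Introduction}

Let $M$ be a three-dimensional manifold without boundary. Given a Riemannian metric, motion by mean curvature in $M$ is described past singularities by the level set equation \cite{CGG,ES,Ilm2}
\begin{equation}\label{ls}
\pa_tu=\Delta u-\frac{\Hess u(\nabla u,\nabla u)}{|\nabla u|^2}\quad\text{in }M\times(0,\infty),\qquad u(\cdot,0)=u_0 .
\end{equation}
Our subject is the dependence of this motion on the metric. We consider smooth metrics $g,g_1,g_2,\dots$ such that, for every compact $K\subset M$,
\[
\left\{\begin{array}{ll}
(i)& g_i\to g\ \text{ uniformly on }K;\\[2pt]
(ii)& \sup_i\int_K(\Scal_{g_i}^-)^{3/2}\,dV_{g_i}<\infty ,
\end{array}\right.\leqno(H_0)
\]
where $\Scal^-=\max\{-\Scal,0\}$. The main example of $(ii)$ is a uniform bound $\Scal_{g_i}\ge-\Lambda$.

Ilmanen \cite{Ilm1} obtained Brakke's flow in Euclidean space as the limit of the Allen--Cahn equation. Pisante and Punzo \cite{PP1,PP2} extended this to manifolds with Ricci curvature bounded below. Their estimates are uniform in the interface thickness, but the constants depend on the metric through the injectivity radius and the Hessian of the distance function. This leaves the question of how much geometry is really needed to control the limiting motion.

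Uniform convergence of the metrics is enough for the $\Gamma$-convergence of the area. It is not enough for the flow, because mean curvature involves first derivatives of the metric. Arbitrarily small oscillations can create minimal surfaces that stop an interface forever; see \cite{FM} for pinning in periodic media. The usual stability theory for \eqref{ls} therefore asks for convergence of the first derivatives.

On the other hand, Gromov \cite{Gr} and Bamler \cite{Bam} showed that lower bounds on scalar curvature survive $C^0$ limits. In dimension three, Jauregui and Lee \cite{JL} used mean convex flows and the Hawking mass to prove that the ADM mass is lower semicontinuous under such limits. Inverse mean curvature flow has been carried over to continuous metrics in \cite{AFNP,FGP1,FGP2}, and weaker limits are studied in \cite{MY}. For limits of metric spaces with lower Ricci bounds, lower semicontinuity of the Willmore energy is proved in \cite{GV}. To our knowledge, convergence of mean curvature flow under a hypothesis on scalar curvature has not been proved before.

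We show that such a hypothesis rules out pinning, and also any slowing down of the flow. Weak set flows and the level set flow $\F_t$ are recalled in Section \ref{pre}. By $\limsup Z_i$ we mean the set of all subsequential limits of points of $Z_i$.

\begin{theorem}\label{main}
Assume $(H_0)$, and let $Z_i\subset M\times[0,\infty)$ be weak set flows for $g_i$. Then $Z=\limsup Z_i$ is a weak set flow for $g$, and $Z(0)=\limsup Z_i(0)$.
\end{theorem}

\begin{theorem}\label{level}
Assume $(H_0)$, let $M$ be closed and $u_0\in C(M)$. Let $u_i$ and $u$ be the viscosity solutions of \eqref{ls} for $g_i$ and $g$. Then $u_i\to u$ uniformly on $M\times[0,t_1]$ for every $t_1<\infty$.
\end{theorem}

\begin{corollary}\label{cor}
Assume $(H_0)$.
\begin{enumerate}
\item[(a)] Let $M$ be closed, and let $\mu^i_t$ be Brakke flows for $g_i$ with $\mu^i_0$ supported in a fixed compact set $\Sigma$. On a bounded time interval, their supports eventually lie in any given neighbourhood of the level set flow of $\Sigma$ for $g$.
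\item[(b)] Let $S_i$ be properly immersed minimal surfaces for $g_i$, of arbitrary area, genus and index. Then $S=\limsup S_i$ is a static weak set flow for $g$. In particular, $S$ is minimal wherever it is a $C^2$ surface.
\end{enumerate}
\end{corollary}

Part (a) applies to the Brakke flows obtained from the Allen--Cahn equation in \cite{PP2}. Subsection \ref{sharp} shows that both theorems fail if $3/2$ is replaced by any smaller exponent, or if $(ii)$ is replaced by a uniform Lipschitz bound on the metrics.

Let us describe the proof. By comparison, it suffices to approximate smooth mean convex $g$-flows by $g_i$-flows. As in the scheme of Sandier and Serfaty \cite{SS}, the essential point is a lower bound for the dissipation $\int H^2$, computed in $g_i$, by the value expected in $g$. One cannot test the first variation directly, since the Christoffel symbols are uncontrolled. Instead we push each time slice slightly outward by the weak inverse mean curvature flow of Huisken and Ilmanen \cite{HI}. By $(ii)$ and Geroch's formula, $\int H^2$ hardly increases. The new surfaces minimize a functional which is stable under $C^0$ perturbations, so they can be varied by a finite amount. This gives a first variation inequality for $g$ (Section \ref{imcf}), and then the required lower bound (Section \ref{diss}). In Section \ref{mc} we conclude for mean convex flows by a relative energy argument, modelled on \cite{FHLS,HL}. Section \ref{gen} treats arbitrary flows by barriers, in the spirit of \cite{BS}.

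Two limitations should be noted. Geroch's formula confines the proof to dimension three. Also, for the Allen--Cahn equation the interface thickness is sent to zero before $i\to\infty$; we do not treat the joint limit.

\section{Preliminaries on weak flows}\label{pre}

\subsection{Weak set flows}
A closed set $Z\subset M\times[0,\infty)$, with slices $Z(t)$, is a \emph{weak set flow} if it has the following property. Let $(p,t_0)\in Z$ with $t_0>0$, let $f$ be smooth with $\nabla f(p,t_0)\ne0$, and suppose that $f\le f(p,t_0)$ on $Z\cap\{t\le t_0\}$ near $(p,t_0)$. Then
\begin{equation}\label{test}
\pa_tf\ge\Delta f-\Hess f(\nu,\nu)\quad\text{at }(p,t_0),\qquad\nu=\nabla f/|\nabla f| .
\end{equation}
This local definition is equivalent to Ilmanen's; see \cite{HW}.

The following facts are in \cite{Ilm2,Ilm3,HW}. Let $M$ be complete with Ricci curvature bounded below and let $\Sigma$ be compact. The \emph{level set flow} $\F_t(\Sigma)$ is a weak set flow starting from $\Sigma$. It contains every weak set flow that starts inside $\Sigma$, and the support of every Brakke flow that does. If $M$ is closed, the solution of \eqref{ls} satisfies $\{u(\cdot,t)\ge\lambda\}=\F_t(\{u_0\ge\lambda\})$, and likewise with $\le$.

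\subsection{Outward minimizing sets}
A smooth metric $h$ on $\R^3$ is \emph{$L$-admissible} if it is Euclidean outside a compact set and $L^{-1}g_{\rm eucl}\le h\le Lg_{\rm eucl}$. In the rest of this section $h$ is such a metric. Balls, distances and diameters are always Euclidean. We write $P(F)$, $P(F;U)$ and $|F|$ for perimeter, relative perimeter and volume, and $W(F)=\int_{\pa F}H^2d\mu$, where $H$ is the sum of the principal curvatures. Recall \cite{Mag} that
\begin{equation}\label{sub}
P(E\cup F)+P(E\cap F)\le P(E)+P(F).
\end{equation}

A \emph{domain} is a compact region with smooth boundary. A bounded set $E$ is \emph{outward minimizing} if $P(E)\le P(F)$ for all bounded $F\supset E$. Let $E$ be an outward minimizing domain. Each component $D$ of $E$ is outward minimizing, as one sees by comparing $E$ with $F\cup(E\setminus D)$. Hence $\R^3\setminus D$ has no bounded component, and $\pa D$ is connected. Comparison with $E\cup B_r(x)$ gives the usual density estimate
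\begin{equation}\label{ext}
|B_r(x)\setminus E|\ge c(L)\,r^3\qquad\text{for }x\notin\inte E,\ r>0 .
\end{equation}

\subsection{Mean convex flows}
Let $E_0$ be a domain with $H>0$ and put $E_t=\F_t(E_0)$. We use the following results of White \cite[Theorem 1.1 and \S3]{Wh}. One has $E_t\subset\inte E_s$ for $t>s$, and $\F_t(\pa E_0)=\pa E_t$. Outside a closed spacetime set of parabolic Hausdorff dimension at most one, $\pa E_t$ is a smooth mean curvature flow. There $H>0$, by the strong maximum principle.

Thus $t=0$ and almost every $t>0$ are \emph{regular}, meaning free of singular points. Up to any finite time, the singular points fill a compact $\mathcal H^2$-null subset of $\R^3$. Off this set, the outer normals of the leaves $\pa E_t$ form a smooth unit vector field with divergence $H>0$. The coarea formula gives
\begin{equation}\label{vol}
\int_{E_0\setminus E_t}f\,dV=\int_0^t\int_{\pa E_s}fH\,d\mu\,ds .
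\end{equation}
A compact $\mathcal H^2$-null set is removable in the divergence theorem for a bounded field. So, for regular $t$,
\begin{equation}\label{en}
P(E_t)+\int_0^tW(E_s)\,ds=P(E_0),
\end{equation}
and $P(F)\ge P(E_t)$ whenever $E_t\subset F\subset E_0$. By \eqref{sub}, if $E_0$ is outward minimizing, then so is $E_t$ for every regular $t$.

\subsection{Inverse mean curvature flow}
Let $D$ be a connected outward minimizing domain. By \cite[Theorem 3.1]{HI} there is a proper, locally Lipschitz weak solution $w\ge0$ of inverse mean curvature flow starting from $D$. We set $w=0$ on $D$ and $D_s=\{w<s\}$ for $s>0$. The following properties are in \cite[\S1, Lemmas 4.2 and 5.1, Formula 5.8]{HI}.

\begin{enumerate}
\item[(I1)] $D_s$ minimizes $P(F)-\int_F|\nabla w|$ among bounded sets $F\supset D$.
\item[(I2)] $D_s$ is outward minimizing. It is connected, with connected $C^{1,\alpha}$ boundary, and $P(D_s)=e^sP(D)$.
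\item[(I3)] For almost every $s$, the weak mean curvature of $\pa D_s$ equals $|\nabla w|$. Hence $\int_{D_s}|\nabla w|^3=\int_0^sW(D_r)\,dr$.
\item[(I4)] $\displaystyle e^{s/2}W(D_s)\le W(D)+\int_0^se^{r/2}\Big(8\pi-\int_{\pa D_r}\Scal\,d\mu\Big)dr$.
\end{enumerate}
Property (I4) is Geroch's formula combined with $\chi(\pa D_r)\le2$.

\section{Uniform estimates for the inverse mean curvature flow}\label{imcf}

In this section $h$ is $L$-admissible, $D$ is a connected $h$-outward minimizing domain, and $w$, $D_s$ are as above. No constant depends on derivatives of $h$. The first lemma localizes an argument of Xu \cite{Xu}.

\begin{lemma}\label{dens}
There are $c_1,C_1>0$, depending only on $L$, such that for $0<s\le1$
\[
|D_s\cap B_{R/2}(x)|^{2/3}>C_1P(D;B_R(x))\quad\Longrightarrow\quad|D_s\cap B_R(x)|\ge c_1R^3 .
\]
In particular, the last inequality holds if $x\in\overline{D_s}$ and $B_R(x)\cap D=\emptyset$. Moreover, $D_1$ lies within distance $C(L)P(D)^{1/2}$ of $D$.
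\end{lemma}

\begin{proof}
Write $B_r=B_r(x)$, and let $r<R$ and $\sigma<s$. Compare $D_\sigma$ with $(D_\sigma\setminus B_r)\cup D$ in (I1). By the coarea formula,
\[
P(D_\sigma;B_r)\le\mathcal H^2(D_s\cap\pa B_r)+P(D;B_R)+\int_0^\sigma P(D_{\sigma'};B_r)\,d\sigma' .
\]
Apply Gronwall's lemma and let $\sigma\uparrow s$. We get
\[
P(D_s;B_r)\le e\,\big[\mathcal H^2(D_s\cap\pa B_r)+P(D;B_R)\big].
\]
Put $V(r)=|D_s\cap B_r|$. The isoperimetric inequality yields $V^{2/3}\le C(V'+P(D;B_R))$ for almost every $r<R$. If $C_1=2C$, the hypothesis gives $V>0$ and $V^{2/3}\le2CV'$ on $(R/2,R)$. Integration proves the implication. The last assertion follows because $|D_1|\le CP(D)^{3/2}$.
\end{proof}

The next lemma is the only place where scalar curvature enters. Bounds for $\nabla w$ in $L^3$ also play a role in \cite{FGP1}.

\begin{lemma}\label{ger}
Let $0<s\le1$, $W(D)\le W_0$ and $\|\Scal^-\|_{L^{3/2}(D_s)}\le\Lambda$. There is $C=C(L,\Lambda,W_0)$ such that
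\begin{equation}\label{l3}
\int_{D_s}|\nabla w|^3\le s\,\big(W(D)+Cs^{1/3}\big),
\end{equation}
and $D_s$ contains every point at distance less than $\frac12e^{-C/s^2}\diam D$ from $D$.
\end{lemma}

\begin{proof}
Let $G$ be the left side of \eqref{l3}. For $r\le s$, property (I4), the coarea formula and H\"older's inequality give
\[
W(D_r)\le W(D)+8\pi s+\int_{D_s}\Scal^-|\nabla w|\le W(D)+8\pi s+\Lambda G^{1/3}.
\]
By (I3), $G\le s(W(D)+8\pi s+\Lambda G^{1/3})$. This implies first $G\le C$, then $G\le Cs$, and finally \eqref{l3}.

Let $d=\diam D$, and suppose that $w(x)\ge s$ and $\rho=\operatorname{dist}(x,D)<d/2$. For $\rho<r<d/2$ the sphere $\pa B_r(x)$ meets the connected set $D$, where $w=0$. It also contains a point where $w\ge s$. Otherwise, for $\sigma$ slightly less than $s$, adding $B_r(x)$ to $D_\sigma$ would strictly decrease the perimeter, contrary to (I2). Morrey's inequality on the sphere, applied to $\bar w=\min\{w,s\}$, gives
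\[
s^3\le Cr\int_{\pa B_r(x)}|\nabla\bar w|^3 .
\]
Divide by $r$ and integrate. We obtain $s^3\log(d/2\rho)\le CG\le Cs$, as required.
\end{proof}

For a smooth surface, $\int(2\di^TX-|X|^2)\,d\mu\le\int H^2d\mu$, where $\di^T$ is the tangential divergence. The following version allows the two sides to be computed in different metrics.

\begin{proposition}\label{fv}
Fix positive numbers $L,\Lambda,W_0,A_0,d_0$, a bounded open set $U$, a smooth metric $g$ on $\R^3$ and a vector field $X\in C^\infty_c(U)$. For each $s\in(0,1]$ there is $\delta>0$ with the following property. If
\[
\|h-g\|_{C^0(U)}\le\delta,\qquad\|\Scal_h^-\|_{L^{3/2}(U)}\le\Lambda,\qquad\overline{D_s}\subset U,
\]
and $P_h(D)\le A_0$, $W_h(D)\le W_0$, $\diam D\ge d_0$, then
\begin{equation}\label{fve}
\frac1s\int_0^s\int_{\pa D_r}\big(2\di^TX-|X|^2\big)\,d\mu\,dr\le W_h(D)+Cs^{1/3}.
\end{equation}
The integrand and the measure on the left are those of $g$, and $C=C(L,\Lambda,W_0)$.
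\end{proposition}

\begin{proof}
Quantities without subscript refer to $g$. By $C'$ we denote constants depending only on the fixed data. Let $\Phi_\tau$ be the flow of $-X$, and let $0<s_1<s$. By Lemma \ref{ger}, if $\tau>0$ is small in terms of $s_1$ and the fixed data, then $\Phi_{-\tau}(D)\subset D_{s_1}$. Thus $\Phi_\tau(D_r)\supset D$ for $s_1<r<s$, and (I1) gives
\[
P_h(D_r)-P_h(\Phi_\tau(D_r))\le\int_{D_r\setminus\Phi_\tau(D_r)}|\nabla w|_h\,dV_h .
\]
Both sets lie in $U$ and have bounded perimeter. Replacing $P_h$ by $P$ and expanding in $\tau$, we find
\begin{equation}\label{fv1}
\tau\int_{\pa D_r}\di^TX\,d\mu\le\int_{D_r\setminus\Phi_\tau(D_r)}|\nabla w|_h\,dV_h+C'(\tau^2+\delta).
\end{equation}

A point $x$ belongs to $D_r\setminus\Phi_\tau(D_r)$ exactly when $w(x)<r\le w(\Phi_{-\tau}x)$. Let $\bar w=\min\{w,s\}$. The integral over $r\in(s_1,s)$ of the first term on the right of \eqref{fv1} is then at most
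\[
\int|\nabla\bar w|_h\,|\bar w\circ\Phi_{-\tau}-\bar w|\,dV_h\le\tau\,(1+C'(\tau+\delta))\,\|\nabla\bar w\|_{L^3}\,\big\||X||\nabla\bar w|\big\|_{L^{3/2}} .
\]
Here we wrote $\bar w\circ\Phi_{-\tau}-\bar w$ as an integral along the flow lines. By the inequalities of H\"older and Young,
\[
\|\nabla\bar w\|_{L^3}\big\||X||\nabla\bar w|\big\|_{L^{3/2}}\le\Big(\int|\nabla\bar w|^3\Big)^{\frac12}\Big(\int|X|^2|\nabla\bar w|\Big)^{\frac12}\le\frac12\int|\nabla\bar w|^3+\frac12\int|X|^2|\nabla\bar w| .
\]
The last integral equals $\int_0^s\int_{\pa D_r}|X|^2d\mu\,dr$. Both integrals are at most $C'$, by \eqref{l3} and (I2). The levels $r<s_1$ contribute at most $C's_1$ to the integral of $\di^TX$. Altogether,
\[
\int_0^s\int_{\pa D_r}\big(2\di^TX-|X|^2\big)d\mu\,dr\le\int_{D_s}|\nabla w|_h^3\,dV_h+C'\Big(s_1+\tau+\frac\delta\tau\Big).
\]
Choose $s_1$, $\tau$ and $\delta$, in this order, so that the last term is at most $s^{4/3}$. Now \eqref{fve} follows from \eqref{l3}.
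\end{proof}

\section{Asymptotic control of the dissipation}\label{diss}

\subsection{The reference flow}\label{ref}
In Sections \ref{diss} and \ref{mc} we fix a smooth mean curvature flow $\pa K_t$ for $g$, defined for $-4a\le t\le b$, where $a,b>0$. We assume that each $K_t$ is diffeomorphic to a closed ball and that $H>0$. Hypothesis $(H_0)$ is needed only near $K_{-4a}$.

We first move the problem to $\R^3$. In the coordinates given by the flow, $g=H^2dt^2+\gamma_t$ on $K_{-4a}\setminus\inte K_b=S^2\times[-4a,b]$, and the area form of $\gamma_t$ has negative $t$-derivative. Extend the positive coefficient $H^2$ and the metrics $\gamma_t$ smoothly to $t<-4a$. We do this keeping that derivative negative, and so that the metric is Euclidean for large $-t$; the area form and the conformal class can be extended separately. The result is a metric on $\R^3$, still called $g$.

Replace $g_i$ by $g+\chi(g_i-g)$, where $0\le\chi\le1$ is a cutoff supported in $\inte K_{-4a}$ and equal to $1$ on $K_{-3a}$. For large $i$ all these metrics are $L$-admissible with a fixed $L$, and
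\[
\delta_i:=\|g_i-g\|_{C^0(\R^3)}\to0,\qquad\|\Scal_{g_i}^-\|_{L^{3/2}(U)}\le\Lambda,\qquad U:=\inte K_{-3a}.
\]
A subscript $i$ refers to $g_i$, and no subscript refers to $g$. Constants $c,C$ are independent of $i$.

Let $T$ be the coordinate $t$, and let $\xi=-\nabla T/|\nabla T|$. Extend $T$ and $\xi$ smoothly into $K_b$ with $|\xi|\le1$, and put $k=\di\xi$. Then
\begin{equation}\label{k}
k>0\ \text{ outside }\inte K_b,\qquad k|\nabla T|=1\ \text{ on the shell }\Omega:=K_{-3a}\setminus\inte K_b .
\end{equation}
For a bounded set $F$ of finite perimeter with outer normal $\nu$, define the \emph{excess}
\[
\E(F)=\int_{\pa^*F}(1-\xi\cdot\nu)\,d\mu=P(F)-\int_Fk\,dV\ge0 .
\]
It vanishes for $F=K_t$. For any smooth function $\varphi$, the divergence theorem gives
\begin{equation}\label{dv}
\Big|\int_{\pa^*F}\varphi\,d\mu-\int_F\di(\varphi\xi)\,dV\Big|\le\sup_{\pa^*F}|\varphi|\ \E(F).
\end{equation}

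Let $\A_i$ be the class of $g_i$-outward minimizing domains $E$ with $K_b\subset E\subset K_{-a}$. They satisfy $P_i(E)\le P_i(K_{-a})\le A_0$ for a fixed $A_0$. The \emph{main component} of $E$ is the one that contains $K_b$.

\subsection{A lower bound for the dissipation}
The key estimate is the following. It is essential that the error is linear in the excess.

\begin{proposition}\label{slope}
There is a constant $C$ such that, for every $\eta>0$ and all large $i$,
\[
\int_{\pa E}k^2\,d\mu_i\le W_i(E)+C\E(E)+\eta\qquad\text{for all }E\in\A_i .
\]
\end{proposition}

Its proof uses two lemmas.

\begin{lemma}\label{alg}
(a) On $\Omega$, the divergence of $k\xi$ along a plane with unit normal $\nu$ satisfies $\di^T(k\xi)\ge k^2-C(1-\xi\cdot\nu)$.

(b) If $D$ is the main component of $E\in\A_i$, then $\E(D)\le\E(E)$ and $P(E\setminus D)\le C\E(E)$.
\end{lemma}

\begin{proof}
(a) Write $\nu=\alpha\xi+e$ with $e\perp\xi$. Since $\xi=-k\nabla T$ has unit length, we have $\langle\nabla_\xi\xi,e\rangle=-e(k)/k$. Hence the mixed terms in $\langle\nabla_\nu(k\xi),\nu\rangle$ cancel:
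\[
\langle\nabla_\xi(k\xi),e\rangle+\langle\nabla_e(k\xi),\xi\rangle=-e(k)+e(k)=0 .
\]
As $\di(k\xi)=k^2+\xi(k)$, we get
\[
\di^T(k\xi)=k^2+(1-\alpha^2)\,\xi(k)-k\langle\nabla_e\xi,e\rangle .
\]
Now use $|e|^2=1-\alpha^2\le2(1-\alpha)$.

(b) The excess is nonnegative and additive over components. Let $\varphi>0$ be the reciprocal of the area density of $\gamma_t$ with respect to a fixed area form on $S^2$. Then $\di(\varphi\xi)=0$ on $\Omega$. Since $E\setminus D\subset\Omega$, the claim follows from \eqref{dv}.
\end{proof}

\begin{lemma}\label{stay}
There is $s_0\in(0,1]$ such that the following holds for large $i$. Let $D$ be the main component of some $E\in\A_i$, and let $D_s$ be its inverse mean curvature flow for $g_i$. Then, for $s\le s_0$,
\[
\overline{D_s}\subset K_{-2a},\qquad\E(D_s)+|D_s\setminus D|\le C\big(\E(D)+s+\delta_i\big).
\]
\end{lemma}

\begin{proof}
Put $F=D_s\cup K_{-a}$. Since $D\subset D_s\cap K_{-a}$ and $D$ is outward minimizing, \eqref{sub} and (I2) give $P_i(F)\le P_i(K_{-a})+(e^s-1)A_0$. As $\E(F)\ge0=\E(K_{-a})$,
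\[
\int_{D_s\setminus K_{-a}}k\,dV\le P(F)-P(K_{-a})\le C(s+\delta_i).
\]
If $\overline{D_s}$ met $\pa K_{-2a}$, Lemma \ref{dens} and \eqref{k} would bound the left side below by a positive constant. This is impossible for small $s$ and large $i$. Since $D_s$ is connected, the inclusion follows. Finally,
\[
\E(D_s)+\int_{D_s\setminus D}k\,dV=\E(D)+P(D_s)-P(D)\le\E(D)+C(s+\delta_i),
\]
and $k\ge c$ on $\Omega$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{slope}]
We may assume $W_i(E)\le W_0:=A_0\max_\Omega k^2$, since otherwise there is nothing to prove. Let $D$ be the main component. Choose $X\in C_c^\infty(U)$ equal to $k\xi$ on $K_{-2a}$, and fix $s\le s_0$. For large $i$, Proposition \ref{fv} applies with $h=g_i$ and $d_0=\diam K_b$. Together with Lemma \ref{alg}(a), it gives
\[
\frac1s\int_0^s\Big(\int_{\pa D_r}k^2d\mu-C\E(D_r)\Big)dr\le W_i(D)+Cs^{1/3}.
\]
By \eqref{dv} with $\varphi=k^2$,
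\[
\int_{\pa D}k^2d\mu\le\int_{\pa D_r}k^2d\mu+C\big(\E(D)+\E(D_r)+|D_r\setminus D|\big).
\]
Using Lemma \ref{stay}, and Lemma \ref{alg}(b) for the other components, we obtain
\[
\int_{\pa E}k^2d\mu_i\le W_i(E)+C\E(E)+C(s^{1/3}+\delta_i),
\]
with $C$ independent of $s$. Choose $s$ small and then $i$ large.
\end{proof}

\subsection{Small components and thin protrusions}
Parts of small area are not seen by the excess, but they matter for the comparison principle. They are excluded by the next result.

\begin{proposition}\label{haus}
Let $t\in[0,b)$, and let $E^i\in\A_i$ satisfy, possibly along a subsequence,
\[
\E(E^i)\to0,\qquad|E^i\triangle K_t|\to0,\qquad\int_{\pa E^i}(H-k)^2d\mu_i\to0,
\]
where $H$ is computed in $g_i$. Then for each $\eta\in(0,a)$ we have $E^i\subset K_{t-\eta}$ for large $i$.
\end{proposition}

\begin{proof}
\emph{Step 1: $E^i$ is connected for large $i$.} Suppose that, along a subsequence, $E^i$ has a component $D^i$ other than the main one. By Lemma \ref{alg}(b), $P_i(D^i)\to0$, and therefore $W_i(D^i)\to0$. By Lemma \ref{dens}, $D^i_1\subset U$ for large $i$. Put $d_i=\diam D^i$. By Lemma \ref{ger}, $D_1^i$ contains a ball of radius $cd_i$. The isoperimetric inequality and the outward minimizing property then give
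\[
cd_i^2\le P_i(D^i)\le Cd_i^2 .
\]
In particular $d_i\to0$.

Translate and rescale so that $0\in D^i$ and $\diam D^i=1$. This preserves $L$, $W_i(D^i)$ and the $L^{3/2}$ norm of the scalar curvature. A subsequence of the rescaled metrics converges locally uniformly to a metric $g_\infty$ with constant coefficients. By Lemma \ref{dens}, $\overline{D_1^i}\subset B_R(0)$ for a fixed $R$.

Take $X\in C_c^\infty(B_{2R}(0))$ with $X(x)=\lambda x$ on $B_R(0)$. For $\lambda>0$ small, $2\di^TX-|X|^2=4\lambda-|X|^2\ge\lambda$ on $B_R(0)$ in the metric $g_\infty$. For each $s\in(0,1]$ and large $i$, Proposition \ref{fv} now gives $c\lambda\le W_i(D^i)+Cs^{1/3}$. Letting $i\to\infty$ and then $s\to0$, we reach a contradiction.

\emph{Step 2.} Write $D=E^i$. Suppose that along a subsequence there are points $x_i\in D\setminus K_{t-\eta}$. Choose $R>0$, independent of $i$, so that $B_R(x_i)$ misses $K_{t-\eta/2}$. We have $P(D)=\E(D)+\int_Dk\to P(K_t)$. Lower semicontinuity of the perimeter in $\inte K_{t-\eta/2}$ therefore implies $P_i(D;B_R(x_i))\to0$.

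Fix $s\le s_0$. Since $W_i(D)$ is bounded, Lemmas \ref{stay} and \ref{ger} show that $D_s$ contains a ball about $x_i$ whose radius is independent of $i$. So the hypothesis of Lemma \ref{dens} holds for large $i$. By that lemma and Lemma \ref{stay},
\[
cR^3\le|D_s\cap B_R(x_i)|\le|D_s\setminus D|+|D\setminus K_t|\le Cs+o(1).
\]
This is false for small $s$.
\end{proof}

\section{Convergence for mean convex initial conditions}\label{mc}

We keep the setting of Subsection \ref{ref}.

\begin{proposition}\label{conv}
For large $i$ there are domains $E_0^i\subset K_{-a}$, with positive mean curvature in $g_i$, whose level set flows $E^i_t$ for $g_i$ have the following property. For every $t_1<b$ and every small $\eta>0$,
\[
K_{t+\eta}\subset E^i_t\subset K_{t-\eta}\qquad\text{for all }t\in[0,t_1]\text{ and all large }i .
\]
\end{proposition}

These flows never leave $E_0^i$, where the metrics were not modified. They are therefore also the level set flows in the original manifold.

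\begin{proof}
\emph{Step 1: initial conditions.} The set $K_0$ need not be mean convex for $g_i$, so we replace it by a set of prescribed mean curvature; a similar device appears in \cite{FGP2}. Choose $m\in C_c^\infty(\R^3)$ with $m\ge0$, $m>k$ in $\inte K_0$, and $m<k$ outside $K_0$. Let $E_0^i$ minimize
\[
P_i(F)-\int_Fm\,dV_i
\]
among bounded sets. Intersection with a fixed large ball does not increase this functional, so a minimizer exists inside that ball. For the metric $g$ the functional equals $\E(F)+\int_F(k-m)\,dV$. Comparison with $K_0$ thus gives
\[
\E(E_0^i)+\int_{E_0^i\triangle K_0}|k-m|\,dV\le C\delta_i .
\]
Hence $\E(E^i_0)\to0$ and $|E^i_0\triangle K_0|\to0$.

Since $m$ is bounded and $L$ is fixed, the minimizers satisfy uniform two-sided density estimates \cite{Mag}. Therefore $K_\eta\subset E^i_0\subset K_{-\eta}$ for large $i$. By regularity theory in dimension three, $E_0^i$ is a domain with $H=m$, and $m>0$ near $\pa K_0$. It is outward minimizing because $m\ge0$.

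\emph{Step 2: the excess.} Write $E_t=E^i_t$. Fix $t_2\in(t_1,b)$ and set
\[
\tau_i=\sup\{t\in[0,t_2]:K_b\subset E_t\}.
\]
For regular $t\le\tau_i$ we have $E_t\in\A_i$. The quantity $e_i(t)=P_i(E_t)-\int_{E_t}k\,dV_i$ differs from $\E(E_t)$ by at most $C\delta_i$. By \eqref{vol} and \eqref{en},
\[
e_i(t)-e_i(0)=\int_0^t\!\int_{\pa E_s}(kH-H^2)\,d\mu_i\,ds=\frac12\int_0^t\!\int_{\pa E_s}\big(k^2-H^2-(H-k)^2\big)\,d\mu_i\,ds .
\]
Proposition \ref{slope} now gives
\[
\E(E_t)+\frac12\int_0^t\!\int_{\pa E_s}(H-k)^2d\mu_i\,ds\le C\int_0^t\E(E_s)\,ds+o(1),
\]
with $o(1)$ uniform in $t$. By Gronwall's lemma, uniformly over regular $t\le\tau_i$,
\begin{equation}\label{ex0}
\E(E_t)\to0,\qquad\int_0^{\tau_i}\!\int_{\pa E_s}(H-k)^2d\mu_i\,ds\to0 .
\end{equation}

\emph{Step 3: the position.} For $t\le\tau_i$ put
\[
y_i(t)=\int(\chi_{E_t}-\chi_{K_t})(t-T)\,dV_i .
\]
The integrand is nonnegative and supported in $\Omega$. Since $T=t$ on $\pa K_t$, formula \eqref{vol} gives, for almost every $t$,
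\[
y_i'=|E_t|_i-|K_t|_i-\int_{\pa E_t}(t-T)H\,d\mu_i .
\]
Let $r_i(t)=\E(E_t)+\int_{\pa E_t}|H-k|\,d\mu_i+\delta_i$, so that $\int_0^{\tau_i}r_i\,dt\to0$ by \eqref{ex0}. Apply \eqref{dv} with $\varphi=(t-T)k$. The integral of $\di(\varphi\xi)$ over $K_t$ vanishes. On $\Omega$ we have $\di(\varphi\xi)=(t-T)\di(k\xi)+1$, by \eqref{k}. Hence
\[
\int_{\pa E_t}(t-T)H\,d\mu_i=\int(\chi_{E_t}-\chi_{K_t})\big[(t-T)\di(k\xi)+1\big]\,dV+O(r_i).
\]
It follows that $y_i'\le C(y_i+r_i)$. As $y_i(0)\to0$, we get $y_i\to0$ uniformly. The set $\{|T-t|\le\eta\}$ has volume at most $C\eta$, so
\begin{equation}\label{l1}
\sup_{t\le\tau_i}|E_t\triangle K_t|\to0 .
\end{equation}

\emph{Step 4: the inner inclusion.} By \eqref{vol}, \eqref{en} and the Cauchy--Schwarz inequality, $|E_t\setminus E_{t'}|_i\le A_0(t'-t)^{1/2}$ for $t<t'$. So for regular $t'\in(\tau_i,\tau_i+\theta)$ we have $|K_{t_2}\setminus E_{t'}|\le C\theta^{1/2}+o(1)$. If $\theta$ is small and fixed, \eqref{ext} forces $K_b\subset E_{t'}$ for large $i$. Thus $\tau_i=t_2$.

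Now \eqref{l1} and \eqref{ext} give $K_{t+\eta/2}\subset E_t$ for all regular $t<t_2$ and large $i$. Since the sets are nested, $K_{t+\eta}\subset E_t$ for all $t\le t_1$.

\emph{Step 5: the outer inclusion.} Suppose that, along a subsequence, $E^i_{s_i}\not\subset K_{s_i-\eta}$ with $s_i\le t_1$. By Step 1, $s_i>\eta/2$ for large $i$. By \eqref{ex0} there are regular times $s_i'\in(s_i-\eta/2,s_i)$ at which $\int(H-k)^2d\mu_i\to0$. We may assume $s_i'\to t$. By \eqref{ex0} and \eqref{l1}, Proposition \ref{haus} applies and gives
\[
E^i_{s_i}\subset E^i_{s_i'}\subset K_{t-\eta/4}\subset K_{s_i-\eta}
\]
for large $i$. This is a contradiction.
\end{proof}

\section{Convergence for general initial conditions}\label{gen}

\subsection{Proof of the main results}
Theorem \ref{main} is local. After changing the metrics outside a coordinate ball, we may suppose that they are admissible metrics on $\R^3$. The hypotheses on $g_i$ and $Z_i$ will be used only inside that ball.

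The flows of Proposition \ref{conv} may be singular, so we use the following form of the comparison principle.

\begin{lemma}\label{comp}
Let $E_t$ be the level set flow of a domain with $H>0$. Let $G_t$ denote either $E_t$ for all $t$, or the complement of $\inte E_t$ for all $t$. Let $Q$ be compact, and let $Z$ be a weak set flow near $Q$ for the same metric. Suppose that
\[
Z(0)\cap Q\cap G_0=\emptyset,\qquad Z(t)\cap\pa Q\cap G_t=\emptyset\quad\text{for }0\le t\le t_1 .
\]
Then $Z(t)\cap Q\cap\inte G_t=\emptyset$ for $0\le t\le t_1$.
\end{lemma}

\begin{proof}
The spacetime track of $G_t$ is closed, and that of $\inte G_t$ is relatively open. Define
\[
Z'(t)=\pa E_t\cup\big(Z(t)\cap Q\cap G_t\big)\quad\text{for }t\le t_1,
\]
and $Z'(t)=\emptyset$ afterwards. This is a closed subset of spacetime. At a point of $\pa E_t$, a test function for $Z'$ is also one for the flow $\pa E_t$. Near any other point, $Z'$ agrees with $Z$ up to time $t_1$. So $Z'$ is a weak set flow with $Z'(0)=\pa E_0$. Hence $Z'(t)\subset\F_t(\pa E_0)=\pa E_t$.
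\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We use repeatedly that a compact set disjoint from $Z$ is disjoint from $Z_i$ for large $i$.

\emph{The initial time.} Clearly $\limsup Z_i(0)\subset Z(0)$. Let $p\notin\limsup Z_i(0)$. Choose a small closed geodesic ball $Q$ about $p$ that misses $Z_i(0)$ for large $i$. Let $K_t$ be the $g$-flow with $K_{-4a}=Q$, where $a,b$ are so small that $p\in\inte K_b$. Apply Proposition \ref{conv}, and Lemma \ref{comp} with $G_t=E_t^i$. They show that $Z_i(t)$ misses $K_b$ for $t\le b/2$ and large $i$. Thus $p\notin Z(0)$.

\emph{Positive times.} Suppose that \eqref{test} fails for $Z$, with test function $f$ at $(p,t_0)$. Normalize so that $f=0$ and $|\nabla f|=1$ there. Take $g$-normal coordinates $(y,z)\in\R^2\times\R$ at $p$ in which $\nabla f(p,t_0)=\pa_z$. Near $(p,t_0)$ and for $t\le t_0$, the set $Z$ lies in $\{z\le-\phi(y,t)\}$, where
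\[
\phi(y,t)=\tfrac12A(y,y)+v\,(t-t_0)+o(|y|^2+|t-t_0|),\qquad v<\tr A .
\]
Choose $A'=A-\gamma I$, with $\gamma>0$, such that $H_0:=\tr A'$ satisfies $H_0>v$ and $H_0\ne0$. Fix $\kappa\in(0,H_0-v)$.

Near $p$, one side of the graph $z=-\frac12A'(y,y)$ is strictly mean convex. Intersect that side with a small ball about $p$ and round off the convex corner. This gives a domain $K$, diffeomorphic to a ball, with $H>0$, whose boundary agrees with the graph near $p$.

For small $\sigma>0$, translate $K$ by $(2H_0-\kappa)\sigma$ in the $z$-direction, and start its $g$-flow $K_t$ at time $t_0-2\sigma$. By smooth dependence on the initial surface, the flow is smooth and strictly mean convex for a time independent of $\sigma$. In a small cylinder $Q=\{|y|\le r,\ |z|\le r\}$ its boundary is a graph $z=-\psi(y,t)$ with
\[
\psi(y,t)=\tfrac12A'(y,y)+H_0(t-t_0)+\kappa\sigma+O(\sigma|y|+\sigma^2),\qquad|t-t_0|\le2\sigma .
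\]
Given $\theta>0$, we can take $r$ and then $\sigma$ so small that, for $|y|\le r$ and $t_0-\sigma\le t\le t_0$,
\[
\phi-\psi\ge\frac\gamma2|y|^2+(H_0-v)(t_0-t)-\kappa\sigma-\theta(|y|^2+\sigma).
\]
With $\theta$ small and $\sigma\ll r^2$, we therefore have $\phi>\psi$ when $t=t_0-\sigma$ and when $|y|=r$. On the other hand, $\psi(0,t_0)>0$.

Let $G_t$ be the closed side of $\pa K_t$ that meets $Q$ in $\{z\ge-\psi\}$. We have shown that $Z(t)$ misses $Q\cap G_t$ at $t=t_0-\sigma$, and misses $\pa Q\cap G_t$ for $t_0-\sigma\le t\le t_0$. Since $Z$ is closed, the latter remains true up to some time $t_0+\sigma'$, with $0<\sigma'<\sigma$. Also $p\in\inte G_{t_0}$.

Apply Proposition \ref{conv} with the origin of time at $t_0-\sigma$, and let $G^i_t$ be the corresponding side of $\pa E^i_t$. For large $i$, the hypotheses of Lemma \ref{comp} hold for $Z_i$ and $G_t^i$ on $[t_0-\sigma,t_0+\sigma']$. Moreover, the track of $Q\cap\inte G^i_t$ contains a fixed neighbourhood of $(p,t_0)$. So $Z_i$ misses that neighbourhood for all large $i$, contrary to $(p,t_0)\in Z$.
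\end{proof}

\begin{proof}[Proof of Theorem \ref{level}]
Suppose the convergence is not uniform. Replacing $u_0$ by $-u_0$ if necessary, we find a number $\lambda$ and a subsequence of points $(x_i,s_i)\to(x,s)$ with $u_i(x_i,s_i)\ge\lambda>u(x,s)$. By Theorem \ref{main}, $\limsup\{u_i\ge\lambda\}$ is a weak set flow for $g$ starting from $\{u_0\ge\lambda\}$. It is therefore contained in $\{u\ge\lambda\}$. But it contains $(x,s)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(a) The support of $\mu^i_t$ lies in the level set flow $Z_i$ of $\Sigma$ for $g_i$. By Theorem \ref{main}, $\limsup Z_i$ lies in the level set flow of $\Sigma$ for $g$. The claim follows by compactness.

(b) By the maximum principle, $S_i\times[0,\infty)$ is a weak set flow for $g_i$, so Theorem \ref{main} applies. Where $S$ is a $C^2$ surface, use \eqref{test} from both sides.
\end{proof}

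\subsection{Sharpness of the hypothesis}\label{sharp}
Fix $\beta\in C_c^\infty(-1,1)$ with $\beta'(0)=-1$, and let $\delta_i\downarrow0$ with $\delta_i<1/2$. On $\R^3$, or on a large flat torus, consider
\[
g_i=e^{2\varphi_i}g_{\rm eucl},\qquad\varphi_i(x)=\delta_i\,\beta\Big(\frac{|x|-\rho_i}{\delta_i\rho_i}\Big).
\]
Then $g_i\to g_{\rm eucl}$ uniformly. The sphere $\{|x|=\rho_i\}$ has mean curvature $e^{-\varphi_i}(2/\rho_i+2\pa_r\varphi_i)=0$, so it does not move. The scalar curvature $-e^{-2\varphi_i}(4\Delta\varphi_i+2|\nabla\varphi_i|^2)$ is $O(\delta_i^{-1}\rho_i^{-2})$, and it is supported in a set of volume $O(\delta_i\rho_i^3)$. Hence
\[
\int|\Scal_{g_i}|^q\,dV_{g_i}\le C\,\delta_i^{1-q}\rho_i^{3-2q}.
\]

If $\rho_i=e^{-1/\delta_i}$, this tends to zero for every $q<3/2$. The static spheres converge to $\{0\}\times[0,\infty)$, which is not a weak set flow: take $f=x_3+|x|^2$ in \eqref{test}. Theorem \ref{level} fails as well. For $u_0=-\min\{|x|,2\}$ we have $u_i\ge-\rho_i$ on the sphere at all times, whereas $u(0,t)<0$ for $t>0$. So the exponent in $(H_0)$ cannot be lowered.

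If $\rho_i=1$, the metrics are uniformly Lipschitz and converge in $C^{0,\alpha}$ for every $\alpha<1$. Still the unit sphere is at rest for each $g_i$, while it shrinks for the limit metric. Thus a bound on the first derivatives of the metrics does not give stability of the flow, although a one-sided bound on scalar curvature does.

\begin{thebibliography}{99}
\bibitem{AFNP} G. Antonelli, M. Fogagnolo, S. Nardulli, M. Pozzetta, \emph{Positive mass and isoperimetry for continuous metrics with nonnegative scalar curvature}, arXiv:2403.15972.
\bibitem{Bam} R. Bamler, \emph{A Ricci flow proof of a result by Gromov on lower bounds for scalar curvature}, Math. Res. Lett. 23 (2016).
\bibitem{BS} G. Barles, P. E. Souganidis, \emph{A new approach to front propagation problems: theory and applications}, Arch. Rational Mech. Anal. 141 (1998).
\bibitem{CGG} Y.-G. Chen, Y. Giga, S. Goto, \emph{Uniqueness and existence of viscosity solutions of generalized mean curvature flow equations}, J. Differential Geom. 33 (1991).
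\bibitem{ES} L. C. Evans, J. Spruck, \emph{Motion of level sets by mean curvature I}, J. Differential Geom. 33 (1991).
\bibitem{FM} W. M. Feldman, P. S. Morfe, \emph{The occurrence of surface tension gradient discontinuities and zero mobility for Allen--Cahn and curvature flows in periodic media}, arXiv:2108.00558.
\bibitem{FHLS} J. Fischer, S. Hensel, T. Laux, T. M. Simon, \emph{The local structure of the energy landscape in multiphase mean curvature flow: weak-strong uniqueness and stability of evolutions}, arXiv:2003.05478.
\bibitem{FGP1} M. Fogagnolo, G. Gatti, A. Pluda, \emph{Scalar curvature bounds for 3D continuous metrics through the Inverse Mean Curvature Flow}, arXiv:2605.20114.
\bibitem{FGP2} M. Fogagnolo, G. Gatti, A. Pluda, \emph{Scalar curvature, Inverse Mean Curvature Flow for continuous metrics and applications}, arXiv:2612.04138.
\bibitem{GV} N. Gigli, I. Y. Violo, \emph{Mean curvature and sharp Willmore inequalities in metric spaces}, arXiv:2607.27012.
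\bibitem{Gr} M. Gromov, \emph{Dirac and Plateau billiards in domains with corners}, Cent. Eur. J. Math. 12 (2014).
\bibitem{HL} S. Hensel, T. Laux, \emph{A new varifold solution concept for mean curvature flow: convergence of the Allen--Cahn equation and weak-strong uniqueness}, arXiv:2109.04233.
\bibitem{HW} O. Hershkovits, B. White, \emph{Avoidance for set-theoretic solutions of mean-curvature-type flows}, arXiv:1809.03026.
\bibitem{HI} G. Huisken, T. Ilmanen, \emph{The inverse mean curvature flow and the Riemannian Penrose inequality}, J. Differential Geom. 59 (2001).
\bibitem{Ilm1} T. Ilmanen, \emph{Convergence of the Allen--Cahn equation to Brakke's motion by mean curvature}, J. Differential Geom. 38 (1993).
\bibitem{Ilm2} T. Ilmanen, \emph{Generalized flow of sets by mean curvature on a manifold}, Indiana Univ. Math. J. 41 (1992).
\bibitem{Ilm3} T. Ilmanen, \emph{Elliptic regularization and partial regularity for motion by mean curvature}, Mem. Amer. Math. Soc. 108 (1994).
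\bibitem{JL} J. L. Jauregui, D. A. Lee, \emph{Lower semicontinuity of mass under $C^0$ convergence and Huisken's isoperimetric mass}, arXiv:1602.00732.
\bibitem{Mag} F. Maggi, \emph{Sets of Finite Perimeter and Geometric Variational Problems}, Cambridge University Press, 2012.
\bibitem{MY} L. Mazurowski, X. Yao, \emph{Scalar curvature under weak limits of manifolds}, arXiv:2605.03136.
\bibitem{PP1} A. Pisante, F. Punzo, \emph{Allen--Cahn approximation of mean curvature flow in Riemannian manifolds I, uniform estimates}, arXiv:1308.0569.
\bibitem{PP2} A. Pisante, F. Punzo, \emph{Allen--Cahn approximation of mean curvature flow in Riemannian manifolds II, Brakke's flows}, arXiv:1308.0570.
\bibitem{SS} E. Sandier, S. Serfaty, \emph{Gamma-convergence of gradient flows with applications to Ginzburg--Landau}, Comm. Pure Appl. Math. 57 (2004).
\bibitem{Wh} B. White, \emph{The size of the singular set in mean curvature flow of mean-convex sets}, J. Amer. Math. Soc. 13 (2000).
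\bibitem{Xu} K. Xu, \emph{Isoperimetry and the properness of weak inverse mean curvature flow}, arXiv:2307.00725.
\end{thebibliography}

\end{document}
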